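\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Cor}[subsection]{Corollary}
\newtheorem{Lem}[subsection]{Lemma}
\newtheorem{Prop}[subsection]{Proposition}
\numberwithin{equation}{section}

\newcommand{\BC}{\mathbb C}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BP}{\mathbb P}
\newcommand{\BA}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CG}{\mathcal G}
\newcommand{\CH}{\mathcal H}
\newcommand{\CM}{\mathcal M}
\newcommand{\CN}{\mathcal N}
\newcommand{\CO}{\mathcal O}
\newcommand{\CT}{\mathcal T}
\newcommand{\CU}{\mathcal U}
\newcommand{\CX}{\mathcal X}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\tS}{\widetilde\Sigma}
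\newcommand{\ico}{\mathrm{ico}}
\newcommand{\tet}{\mathrm{tet}}
\newcommand{\mix}{\mathrm{mix}}
\newcommand{\triv}{\mathrm{triv}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hur}{Hur}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}

\title[Hexagonal curves of odd genus]{Stable rationality of the moduli of hexagonal curves of odd genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the moduli space of hexagonal curves of odd genus $g\geq11$ is stably rational if $g\not\equiv25\pmod{30}$. For $g\equiv25\pmod{30}$ we prove that it is unirational and has an integral decomposition of the diagonal. The proof identifies sextic covers of a conic with icosahedral $E_8$-bundles and linearizes the latter by a Hecke modification.
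\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
We work over $\BC$. Let $\Hur_{g,d}$ be the variety of connected simply branched covers of $\BP^1$ of degree $d$ and genus $g$, and let $\CH_{g,d}=\Hur_{g,d}/PGL_2$. If $g>2d-2$, then $\CH_{g,d}$ is birational to the locus of $d$-gonal curves in $M_g$~\cite{ac}.

For $d\leq5$ these spaces are unirational~\cite{ac}, since a cover of degree at most five is given by a tensor subject to no equations. The relevant representations come from gradings of the Lie algebras of types $G_2,F_4,E_8$, cf.~\cite{wy}. The trigonal loci are rational by the work of N.~Shepherd-Barron and S.~Ma, see~\cite{ma1}, and so are many tetragonal loci~\cite{ma2}. No such description is available for $d=6$. The closest earlier result is due to F.~Gei\ss~\cite{ge}, who used liaison to show that $\CH_{g,6}$ is unirational for $5\leq g\leq28$ and $g=30,31,33,35,36,40,45$; see~\cite[\S1]{st} for a survey.

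We study stable rationality for $d=6$ and odd $g$. The target of the generic cover is a conic over the function field of $\CH_{g,6}$, and it carries a line bundle of degree $g+5$. For even $g$ this makes it a projective line. For odd $g$ we have no rational point at our disposal, and all constructions must be carried out over an arbitrary conic.

\subsection{}
A smooth projective variety $X$ has an \emph{integral decomposition of the diagonal} if its generic point is rationally equivalent, over $\BC(X)$, to a point of $X(\BC)$. This property is a stable birational invariant, it holds for stably rational varieties, and it forces the unramified cohomology to be trivial, see~\cite{cl}.

\begin{Thm}\label{main}
Let $g\geq11$ be odd.

\emph{(a)} If $g\not\equiv25\pmod{30}$, the hexagonal locus in $M_g$ is stably rational.

\emph{(b)} If $g\equiv25\pmod{30}$, it is unirational, and its smooth projective models have an integral decomposition of the diagonal.
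\end{Thm}

A.~Borovik~\cite{bo} discovered that $E_8(\BC)$ contains a copy of the icosahedral group $\fA_5$ whose centralizer is the symmetric group $\fS_6$. Thus $B\fS_6$ is open in a stack $\CX_\ico$ of $\fA_5$-equivariant $E_8$-bundles on the sphere. We show that a general map from a conic to $\CX_\ico$ is the same thing as a simply branched sextic cover. Now $\CX_\ico$ is also a stack of bundles on a line with three parahoric points, and a Hecke modification changes the types of these points. For a suitable choice the new stack is, outside codimension two, the classifying stack of a group $(PGL_3\times\Gm)\ltimes U$ with $U$ a vector group. Bundles with such a structure group are parametrized by a vector space.

The use of Hecke correspondences in rationality questions is modelled on the work of A.~King and A.~Schofield~\cite{ks}. The description of a bundle on $\BP^1\times\BP^1$ by its jumping lines is the factorization property of instantons, see~\cite{bfg}.

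\subsection{}
In Section~\ref{example} we compute with the family of parahoric subgroups swept out by a root subgroup $SL_2$. It serves as the local model for everything that follows.

In Section~\ref{parahoric} we introduce the moduli stacks and the Hecke correspondences between them.

In Section~\ref{algebra} we study Borovik's subgroup and prove that the relevant fibers of the correspondences are rational.

In Section~\ref{geometry} we describe the general points of the moduli stacks and locate the Hurwitz space among their components.

Theorem~\ref{main} is proved in Section~\ref{proof}, and Section~\ref{discussion} records what remains open.

\section{An example}\label{example}

\subsection{Notations}\label{notations}
Let $G$ be the simple group of type $E_8$, with Lie algebra $\fg$ and maximal torus $T$. We identify both the characters and the cocharacters of $T$ with the lattice $\Lambda$ of vectors in $\BZ^8\cup(\BZ+\frac12)^8$ with even sum of coordinates. We fix the root $\alpha=e_1+e_2$. Let $S\simeq SL_2$ be the corresponding subgroup, and $B\subset S$ the Borel subgroup containing the root group $U_\alpha$. The centralizer of $S$ is $E_7$, and
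\begin{equation}\label{strings}
\fg=\fe_7\oplus(\BC^2\otimes\BC^{56})\oplus\fsl_2 .
\end{equation}

The \emph{type} of a semisimple element is the root system of its centralizer. We need the following facts, see e.g.~\cite{cg1}; all traces are taken in $\fg$.
\begin{itemize}
\item An involution has type $D_8$ or $A_1E_7$, with trace $-8$ or $24$.
\item An element of order $3$ has type $A_8$, $E_6A_2$, $D_7$ or $E_7$, with $72,78,84$ or $126$ roots and trace $-4,5,14$ or $77$.
\item An element of order $5$ has at least $40$ roots, with equality only for the type $A_4A_4$.
\end{itemize}
In each of these cases the order and the type determine the conjugacy class.

For $y\in\Lambda\otimes\mathbb Q$, let $P_y\subset G(\BC((t)))$ be the parahoric subgroup generated by $T(\BC[[t]])$ and the $U_\beta(t^j\BC[[t]])$ with $\beta(y)+j\geq0$. We keep the same notation for the group scheme over $\BC[[t]]$. Its reductive quotient $L_y=P_y/P_y^+$ is isomorphic to the centralizer of $\exp(2\pi iy)$, and the conjugacy class of this element determines that of $P_y$. The type of $y$ is the type of this element.

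\subsection{The local model}
Suppose that $\alpha(y)\geq0$. Then $B\subset P_y$, so the $B$-torsor $S\to S/B=\BP^1$ induces a $P_y$-torsor $\CE_y$ on $\BP^1_{\BC[[t]]}$. It is canonically trivial over $\BC((t))$. If $\alpha(y)=0$, it is trivial.

\begin{Lem}\label{cohomology}
\emph{(a)} If $y\in\Lambda$, then $H^1(\ad\CE_y(-1))$ has length $60\,\alpha(y)$. If moreover $\alpha(y)=1$, then $H^1(\ad\CE_y)$ has length $1$.

\emph{(b)} If $0<\alpha(y)<1$, then $H^1(\ad\CE_y)=0$, while $H^1$ of the bundle associated with $\Lie P_y^+$ has length $1$.
\end{Lem}

\begin{proof}
Decompose each $\fg t^j$ into irreducible $S$-modules according to~\eqref{strings}, compatibly with the action of $T$. Then $\Lie P_y$ is a product of $B$-submodules of these summands. A whole summand gives a trivial bundle. The proper nonzero submodule of $\BC^2$ gives $\CO(-1)$. The two proper nonzero submodules of $\fsl_2$ give $\CO(-2)$ and $\CO(-1)^2$.

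In (a), with $c=\alpha(y)$, these three bundles occur $56c$, $c$ and $c$ times. In (b), $\CO(-2)$ does not occur for $\Lie P_y$, and it occurs once, with $j=0$, for $\Lie P_y^+$.
\end{proof}

\subsection{A parameter}
For $u\in\Gm$, let $\iota_u$ be the automorphism $\Ad\alpha(\sqrt u)$ of $S$, and let $\CE_{y,u}$ be the torsor induced by $\iota_u|_B$. Assume that $0<\alpha(y)<1$. Then $U_\alpha\subset P_y^+$, so the associated $L_y$-torsor $E$ on $\BP^1$ does not depend on $u$: it is induced from $\CO(-1)$ by the cocharacter $\alpha$. The torsors $\CE_{y,u}$ are all isomorphic over $\BC$, but the parameter $u$ will matter over nonclosed fields.

\begin{Lem}\label{parameter}
Let $r\geq1$. For every automorphism of $E$ there is a unique $u$ such that this automorphism lifts to an isomorphism $\CE_{y,1}\simeq\CE_{y,u}$ modulo $t^r$. The lifts form a torsor under a unipotent group.
\end{Lem}

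\begin{proof}
The group $\Aut E$ is an extension by a unipotent group of the centralizer $M$ of the cocharacter $\alpha$ in $L_y$. The roots of $M$ are orthogonal to $\alpha$. Hence the root $\alpha$ extends to a character $\delta$ of $\Aut E$, and $\ker\delta$ is connected because $\alpha$ is indivisible.

The group $A=\Aut\CE_y$ is the intersection of the $S$-conjugates of $P_y$. By Lemma~\ref{cohomology}(b), automorphisms modulo $t^r$ lift to $A$, and the image of $A$ in $\Aut E$ has codimension one. Let $f\in\fg_{-\alpha}$ be nonzero; note that $f\notin\Lie P_y$. Since $S$ normalizes $A$, we have $\Ad(a)f-f\in\Lie P_y$ for $a\in A$. The image of $a$ in $L_y$ lies in a parabolic subgroup with Levi factor $M$, so the coefficient of $f$ in $\Ad(a)f$ is $\delta(a)^{-1}$. Thus $\delta(a)=1$, and the image of $A$ is $\ker\delta$.

Multiplication by $\alpha(s)$ is an isomorphism $\CE_{y,1}\simeq\CE_{y,s^2}$, and $\delta(\alpha(s))=s^2$. Therefore the isomorphisms $\CE_{y,1}\simeq\CE_{y,u}$ induce exactly the automorphisms in $\delta^{-1}(u)$. The last assertion holds because $P_y^+$ is prounipotent.
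\end{proof}

\section{Parahoric bundles}\label{parahoric}

\subsection{Four stacks}\label{stacks}
Let $\Sigma$ be a projective line with three marked points $p_1,p_2,p_3$. Given $y_1,y_2,y_3$, let $\CG$ be the group scheme on $\Sigma$ equal to $G$ away from the $p_i$ and to $P_{y_i}$ at $p_i$. Let $\CX$ be the stack of $\CG$-torsors. We will use the following types.
\[
\begin{array}{l|l|l}
 &\text{types of }y_1,y_2,y_3&\Gamma\\ \hline
\CX_\triv&E_8,\ E_8,\ E_8&1\\
\CX_\ico&D_8,\ A_8,\ A_4A_4&\fA_5\\
\CX_\tet&D_8,\ A_8,\ A_8&\fA_4\\
\CX_\mix&D_8,\ A_8,\ E_6A_2\quad\text{or}\quad D_8,\ E_6A_2,\ A_8&\fA_4
\end{array}
\]
Here $\Gamma$ acts on a projective line $\tS$ with quotient $\Sigma$, and the ramification index $m_i$ over $p_i$ is the order of $\exp(2\pi iy_i)$. According to~\cite[Theorem~5.3.1]{bs} (see also~\cite{pr}), $\CX$ is the stack of $\Gamma$-equivariant $G$-bundles on $\tS$ on which the stabilizers act by elements of the given types. Locally, $\CE_{y_i}$ corresponds to $\CE_{m_iy_i}$.

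According to~\cite[Proposition~1, Theorems~2 and~3]{he}, $\CX$ is smooth and connected, and $\Pic\CX$ is an extension of $\BZ$ by the character group of $\prod L_{y_i}$. Our $L_{y_i}$ are semisimple, so
\begin{equation}\label{picard}
\Pic\CX\simeq\BZ .
\end{equation}

\subsection{Maps from a conic}\label{maps}
Let $Q$ be a smooth conic over a field $K\supset\BC$. A map $Q\to\CX$ is a $\CG$-torsor $\CF$ on $\Sigma\times Q$. We denote by $\CM(Q)$ the open substack of those maps for which $\CF$ is trivial on the geometric generic fiber of $\Sigma\times Q\to\Sigma_K$. It inherits the subscript of $\CX$.

View a geometric point $\CF$ as a bundle on $\tS\times\BP^1$, and put
\[
\nu(\CF)=-\frac{\chi(\ad\CF(-1,-1))}{60\,|\Gamma|}.
\]
This function is locally constant. The direct image of $\ad\CF(0,-1)$ on $\tS$ is a torsion sheaf placed in degree $1$. Hence $\nu$ is a sum of local contributions of the points of $\Sigma$. By Lemma~\ref{cohomology}(a), a point near which $\CF\simeq\CE_y$ contributes $\alpha(y)$.

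The same remark about the direct image gives $H^2(\ad\CF(0,-1))=0$, and hence $H^2(\ad\CF)=0$. By deformation theory we obtain

\begin{Lem}\label{smooth}
The stack $\CM(Q)$ is smooth, and the evaluation morphism $\CM(Q)\times Q\to\CX\times Q$ is smooth. \qed
\end{Lem}

In particular, a general member of any component of $\CM(Q)$ avoids a given closed substack of $\CX$ of codimension two, and is transversal to a given reduced divisor.

\subsection{Models}\label{models}
We will use two conics. The first is $\BP^1$ over $K=\BC$. For it, a \emph{model} is any of the families $\CE_{y,u}$, $u\in\Gm$, with $0\leq\alpha(y)<1$.

The second is the \emph{generic conic}. Let $K=\BC(\fsl_2\oplus\fsl_2)^{PGL_2}$; this field is purely transcendental over $\BC$. Let $\CT$ be the generic $PGL_2$-torsor over $K$, and $Q=\CT/B$. The torsor $\CE_{y,u}$ is only $SL_2$-equivariant, so it must be corrected before we can twist it by $\CT$.

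Let $(m,s)$ be one of $(5,5),(3,5),(3,3)$. Let $0<c<m$, and let $\epsilon\in\{0,1\}$ be the parity of $c$. Choose $v\in\Lambda$ with $s$ coordinates, among them $v_1$ and $v_2$, equal to $c/2$, with $v_3=v_4=m\epsilon/2$, and with the remaining coordinates in $m\epsilon/2+m\BZ$. This is possible since $m$ is odd. Put $y=v/m$, so that $\alpha(y)=c/m$. The number of roots taking integer values at $y$ is
\[
s(s-1)+2(8-s)(7-s)+2^{7-s}\cdot\#\{\eta\in\{\pm1\}^s:\ m\text{ divides }\textstyle\sum\eta_i\},
\]
that is, $40$, $72$, $78$ in the three cases. So $y$ has type $A_4A_4$, $A_8$, $E_6A_2$ respectively.

The affine roots $e_1-e_2$, $e_3+e_4-\epsilon$, $e_3-e_4$ vanish at $y$. They are orthogonal to each other and to $\alpha$. Let $\phi\colon SL_2\to P_y$ be the product of the three corresponding root homomorphisms; it commutes with $S$. The linear parts of our four roots add up to $2(e_1+e_3)$. Hence $\rho_u=\iota_u\cdot\phi$ is a homomorphism $PGL_2\to G(\BC[u^{\pm1}]((t)))$, and it sends $B$ into $P_y$. We define the \emph{model of degree $c$} to be the torsor induced from $\CT\to Q$ by $\rho_u|_B$.

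Over $\overline K$ this model becomes $\CE_{y,u}$, because $\phi(SL_2)\subset P_y$. Its $L_y$-torsor $E$ on $Q$ does not depend on $u$. It is trivial at the generic point of $Q$, being induced from a split solvable group. The \emph{model of degree $0$}, for $y$ of type $A_8$ or $A_4A_4$, is the constant family of trivial torsors.

Two models are \emph{matched} if they are identified after inverting $t$. On $\BP^1$ any two models are matched. On the generic conic, the models of degree $0$ are matched with each other. A model of positive degree becomes, after inverting $t$, the pullback of the $G$-torsor $\rho_{u*}\CT$, which depends only on $\epsilon$ and $u$. Thus \emph{any two models of positive degrees of the same parity are matched}, whatever their types.

\subsection{Level structures}\label{level}
Fix models at some of the points $p_i$, and write $\CM=\CM(Q)$. For $1\leq r\leq\infty$, let $\CM^r$ classify $\CF\in\CM$ together with, at each of these points, a parameter $u_i$ and an isomorphism modulo $t^r$ between $\CF$ and the model with parameter $u_i$.

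By Lemma~\ref{cohomology}(b) the models are rigid. Hence $\CM^r\to\CM$ is smooth for finite $r$, its image is the open substack of those $\CF$ which are geometrically isomorphic to the models, and $\CM^{r+1}\to\CM^r$ is an affine bundle.

Let $\CF$ be a point of this image over a field $F\supset K$. Let $E'_i$ be the $L_{y_i}$-torsor on $Q_F$ obtained from $\CF|_{p_i\times Q}$, and $E_i$ that of the model. By Lemma~\ref{parameter},
\begin{equation}\label{fiber}
\text{the fiber of $\CM^r$ over $\CF$ is $F$-birational to }\BA^N\times\prod_i\Isom(E'_i,E_i)
\end{equation}
for some $N$. (For a trivial model the factor $\BA^N$ includes the free parameter $u_i$.) This fiber is irreducible, so the components of $\CM^r$ correspond to the components of $\CM$ which meet the image.

For large $r$ the generic point of a given component of $\CM^r$ has no automorphisms. So the component has a function field $K_r$, and $K_{r+1}$ is purely transcendental over $K_r$. We call $\bigcup K_r$ the function field of the component of $\CM^\infty$.

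\begin{Prop}\label{hecke}
Replace the types and the models at the chosen points by matched ones, and denote the new stack by $\CM'$. Then $\CM^\infty\simeq\CM'^\infty$. For large $r,r'$, the corresponding components of $\CM^r$ and $\CM'^{r'}$ are stably birational over $K$.
\end{Prop}

\begin{proof}
The isomorphism keeps the torsor away from the chosen points and glues in the new models, by the Beauville--Laszlo theorem~\cite{bl}.

Let $A,A'$ be the automorphism groups of the old and the new models, and $A_r,A'_r$ their congruence subgroups. Then $\CM^r=\CM^\infty/A_r$ and $\CM'^{r'}=\CM^\infty/A'_{r'}$. Both $A$ and $A'$ come from smooth affine group schemes over the formal disc, with the same generic fiber. Hence $A_{r''}\subset A'_{r'}\subset A_r$ for $r\ll r'\ll r''$. The generic fiber of the resulting map $\CM'^{r'}\to\CM^r$ is a homogeneous space of a unipotent group in characteristic zero, and so it is an affine space.
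\end{proof}

\section{Algebra}\label{algebra}

\subsection{Borovik's subgroup}
According to~\cite{bo} (see also~\cite{cg2}), $G$ contains a subgroup $\fA_5$ with centralizer $J_\ico=\fS_6$. Since this centralizer is finite, the elements of $\fA_5$ of orders $2,3,5$ have types $D_8$, $A_8$, $A_4A_4$~\cite[1.7, 1.10]{lu}. Let $\fA_4=V\rtimes\langle\sigma\rangle\subset\fA_5$, where $V$ is the four-group. Let $J_\tet$ be the centralizer of $\fA_4$, and let $\gamma\in\fS_6$ be a transposition.

\begin{Lem}\label{borovik}
\emph{(a)} $J_\tet=(PGL_3\times PGL_3)\rtimes\langle\gamma\rangle$, and $\gamma$ interchanges the factors.

\emph{(b)} The involution $\gamma$ has type $A_1E_7$. So we may assume that $\gamma=\alpha(-1)$, with centralizer $S\cdot E_7$.

\emph{(c)} The projection $\fA_5\to S/\{\pm1\}=PGL_2$ is injective. The centralizer $PGL_3\times\langle\gamma\rangle$ of $\gamma$ in $J_\tet$ equals $J_\tet\cap E_7$.

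\emph{(d)} The embedding of this diagonal $PGL_3$ into the centralizer $SL_9/\mu_3$ of $\sigma$ is the tensor square of a three-dimensional projective representation.
\end{Lem}

\begin{proof}
(a) The traces in Section~\ref{notations} give $\dim\fg^V=56$ and $\dim\fg^{\fA_4}=16$. The centralizer of one involution of $V$ is a half-spin group of type $D_8$. For dimension reasons, a second involution maps to the class of $\mathrm{diag}(1^8,-1^8)$ in $PSO_{16}$. So the identity component $C$ of the centralizer of $V$ has type $D_4D_4$, and its index is at most $2$, the order of the fundamental group of the half-spin group. Any element of the centralizer outside $C$ interchanges the two factors. Indeed, an element of $O_8\times O_8$ with determinants $(-1,-1)$ anticommutes with the lift of $\mathrm{diag}(1^8,-1^8)$, and $-1$ survives in the half-spin group.

The center of $C$ is $V$, and each factor is $Spin_8$ with center $V$. Hence $\sigma$ acts on each factor by an outer automorphism of order $3$, whose fixed subgroup is $G_2$ or $PGL_3$. Since $\dim\fg^{\fA_4}=16$ and $V^\sigma=1$, we get $C^\sigma=PGL_3\times PGL_3$. This group does not contain $\fS_6$, because $PGL_3$ does not. So $C^\sigma\cap\fS_6=\fA_6$ and $\gamma\notin C$.

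(b) The trace of $\gamma$ on $\Lie C$ is zero. The other three eigenspaces of $V$ are permuted by $\sigma$, which commutes with $\gamma$. So the trace of $\gamma$ on $\fg$ is divisible by $3$.

(c) By (a), the Lie algebra $\fsl_2^{\fA_4}\oplus\fe_7^{\fA_4}$ is isomorphic to $\fsl_3$. Thus $\fsl_2^{\fA_4}=0$. The projection is therefore nontrivial on the simple group $\fA_5$, hence injective. The second assertion follows because $\fA_4$ has trivial centralizer in $PGL_2$.

(d) A nine-dimensional projective representation of $PGL_3\times PGL_3$ which is nontrivial on both factors is a tensor product of two three-dimensional ones. They agree on the diagonal since $\gamma\in SL_9/\mu_3$ interchanges them.
\end{proof}

From now on we take $\tS=S/B$, with the action of $\fA_4\subset\fA_5$ given by (c).

\subsection{Forms of the models}
Let $Q$ be the generic conic. We write $[Q]$ for its Brauer class, and $SL_1(Q)$, $PGL_1(Q)$ for the groups of its quaternion algebra. Let $E$ be the $L_y$-torsor of one of the models.

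\begin{Prop}\label{forms}
The group $\Aut E$ is $K$-rational. Let $F\supset K$, and let $E'$ be an $L_y$-torsor on $Q_F$ which is geometrically isomorphic to $E$ and trivial over $F(Q)$. Then $E'\simeq E_F$.
\end{Prop}

\begin{proof}
In degree $0$, the group $\Aut E=L_y$ is a quotient of $SL_9$ or $SL_5\times SL_5$ by $\mu_m$ with $m$ odd. The torsor $E'$ is pulled back from $F$, and it is trivial as soon as its class in $H^2(F,\mu_m)$ is. This class dies in $F(Q)$ and has odd order, so it vanishes.

Now let the degree be positive, and let $M$ be the centralizer of the cocharacter $\alpha$ in $L_y$. The Harder--Narasimhan reduction of $E'$ is defined over $F$ and gives an $M$-torsor $E'_M$. The group $M'=\Aut E'_M$ is the reductive quotient of $\Aut E'$. Let $M^E$ be the same group for $E$; it is the twist of $M$ by $\CT$ through $\phi$. We claim that $M'$ and $M^E_F$ have the same Tits index.

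Geometrically $E'_M$ is induced by the central cocharacter $\alpha$. So its adjoint torsor is pulled back from $F$, and $M'$ is the corresponding inner form of $M$. This form splits over $F(Q)$, because for a Levi subgroup the map $H^1(F(Q),M)\to H^1(F(Q),L_y)$ has trivial kernel. If $Q_F$ is split, this proves the claim, so assume that it is not.

Consider an irreducible representation of $M$ on which $\alpha$ has weight $w$. The associated vector bundle is geometrically a sum of copies of $\CO(-w)$. Its endomorphism algebra is the Tits algebra~\cite{ti} of the representation, and so this algebra has class $w[Q]$. This determines the index of every factor of $M'$ of type $A$.

Another factor occurs only if $y$ has type $E_6A_2$. Then $\alpha$ restricts to a minuscule coweight of $E_6$, the factor has type $D_5$, and its half-spin representations occur in $\fe_6$ with $w=\pm1$. The vector representation occurs in their squares, so its Tits algebra is split. Hence this factor of $M'$ is defined by a ten-dimensional quadratic form with Clifford invariant $[Q]$ which becomes hyperbolic over $F(Q)$. The anisotropic part of such a form is a multiple of the norm form of $Q$~\cite[X.4]{lam}, so it has dimension $0$, $4$ or $8$. The Clifford invariant excludes $0$ and $8$. All of this applies to $M^E_F$ as well, and the claim follows.

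Let $M_0\subset M$ be the Levi subgroup with roots $\pm(e_1-e_2)$, $\pm e_3\pm e_4$. It contains the image of $\phi$, so its twist $M_0^E$ is a Levi factor of a $K$-parabolic subgroup of $M^E$. By the claim, $M'$ has an $F$-parabolic subgroup of the same type. Hence the class of $E'$ in $H^1(F,\Aut E)=H^1(F,M^E)$ comes from $H^1(F,M_0^E)$.

Three orthogonal roots span a primitive sublattice of $\Lambda$. So the center of $M_0^E$ is a split torus, and its derived group is $SL_1(Q)^3$, with a split torus as the quotient. By Hilbert's Theorem~90, in the sequence
\[
H^1(F,SL_1(Q)^3)\to H^1(F,M_0^E)\to H^1(F,PGL_1(Q)^3)
\]
the first map is surjective and the second has trivial kernel. The composite factors through $H^1(F,GL_1(Q)^3)=1$. Thus $H^1(F,M_0^E)=1$ and $E'\simeq E_F$.

Finally, $\Aut E$ is birational to the product of $M_0^E$ and an affine space, and $M_0^E$ is a torsor under a split torus over the rational variety $PGL_1(Q)^3$.
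\end{proof}

Together with~\eqref{fiber} this gives

\begin{Cor}\label{rational}
Fix models on the generic conic at $p_2$ and $p_3$. Let $\CF$ be an $F$-point of the image of $\CM^r\to\CM$ such that $E'_2$ and $E'_3$ are trivial over $F(Q)$. Then the fiber of $\CM^r$ over $\CF$ is $F$-rational. \qed
\end{Cor}

\section{Geometry}\label{geometry}

\subsection{Covers}\label{covers}
Let $\CX$ be $\CX_\ico$ or $\CX_\tet$, and let $J$ be $J_\ico$ or $J_\tet$. The trivial bundle on $\tS$, with $\Gamma$ acting through its embedding into $G$, is rigid and has automorphism group $J$. So $BJ$ is a dense open substack of $\CX$.

Let $\CN(Q)$ classify a reduced divisor $Z\subset Q$ together with a $J$-torsor on the square root stack of $Q$ along $Z$, on which the inertia acts by conjugates of $\gamma$. Thus $\CN_\ico(Q)$ is the stack of simply branched sextic covers of $Q$, possibly disconnected. By Lemma~\ref{borovik}(a), $\CN_\tet(Q)$ is the stack of smooth double covers $C\to Q$ equipped with a $PGL_3$-torsor on $C$.

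We attach a map $Q\to\CX$ to each point of $\CN(Q)$. The induced $G$-torsor on the root stack is a torsor on $Q$ with parahoric structure $P_{\alpha/2}$ along $Z$, and $\Gamma$ acts on it by automorphisms. The reductive quotient of $P_{\alpha/2}$ is $S\cdot E_7$. The preimage of $B\cdot E_7$ is contained in $P_\alpha$, which is a conjugate of $P_0$. So a reduction to $B\cdot E_7$ along $Z$ produces an ordinary $G$-bundle on $Q$. Such reductions are the sections of a $\BP^1$-bundle over $Z$, and by Lemma~\ref{borovik}(c) this bundle is canonically $\tS\times Z$. The tautological reduction gives a $\Gamma$-equivariant $G$-bundle $\CF$ on $\tS\times Q$. The construction works in families.

Near a point of $Z$, the bundle $\CF$ is a copy of $\CE_y$ with $y\in\Lambda$ and $\alpha(y)=1$, where now $\BP^1=\tS$ and $t$ is a coordinate on $Q$. Computing $\chi$ by the projection to $Q$, we get from Lemma~\ref{cohomology}(a)
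\begin{equation}\label{branch}
\deg Z=|\Gamma|\,\nu(\CF).
\end{equation}

\begin{Prop}\label{birational}
This construction identifies a dense open substack of any component of $\CM(Q)$ with an open substack of $\CN(Q)$.
\end{Prop}

\begin{proof}
Consider the formal arc in $\CX$ given by $\CF$ at a point of $Z$. By Lemma~\ref{cohomology}(a), $H^1(\tS,\ad\CF)$ has length $1$ along this arc. So the special fiber has a one-dimensional space of first order deformations, and the Kodaira--Spencer class is nonzero. In other words, the arc is a miniversal deformation. Hence its special point is a smooth locally closed divisor $D\subset\CX$, and $BJ\cup D$ is open.

Invertible functions on $BJ$ are constant. Therefore the prime divisors contained in $\CX\setminus BJ$ are linearly independent in $\Pic\CX$. By~\eqref{picard} there is only one of them, so the complement of $BJ\cup D$ has codimension at least two. By Lemma~\ref{smooth}, a general member of any component of $\CM(Q)$ lands in $BJ\cup D$ and is transversal to $D$.

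We are comparing smooth stacks in characteristic zero. So it suffices to show that, on geometric points, our construction is an equivalence onto the groupoid of such transversal maps. Away from $Z$ this is a tautology, and the question is local at the points of $Z$. A transversal arc is miniversal, so it is isomorphic to ours after a change of coordinate. Our arc does not depend on a coordinate, which proves essential surjectivity.

An automorphism over the punctured disc is an element of $G((t))$ commuting with $\Gamma\subset P_{\alpha/2}$. If it extends to $\CF$, then it fixes all the vertices of the building parametrized by $\tS$. These include $0$ and $\alpha$, so it fixes their midpoint and lies in $P_{\alpha/2}$. Hence it comes from an automorphism of the $J$-torsor on the root stack. This proves full faithfulness.
\end{proof}

\subsection{The mixed stack}
The general point of $\CX_\mix$ is an unstable bundle, and no branch divisor appears.

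\begin{Prop}\label{mixed}
The stack $\CX_\mix$ contains an open substack $BJ_\mix$ whose complement has codimension at least two. Here $J_\mix=(PGL_3\times\Gm)\ltimes U$ with $U$ a vector group. At the point $p_i$ of type $A_8$, the homomorphism $PGL_3\to L_{y_i}$ is the one in Lemma~\emph{\ref{borovik}(d)}.
\end{Prop}

\begin{proof}
Let $\widetilde\Gamma\subset S\times E_7$ be the preimage of $\fA_4$, and let $\kappa$ be a character of $\fA_4$ of order $3$. Then $\widetilde\Gamma$ acts on the line bundle $\CO(1)\otimes\kappa$ on $\tS$ through $S$, and on the trivial $E_7$-torsor through $E_7$. Pushing these torsors to $G$ by means of $\alpha(\Gm)\cdot E_7\subset G$, we obtain an $\fA_4$-equivariant $G$-bundle $\CF_\kappa$.

Let us find its types. At the points of order $2$ the type is $D_8$, since $\kappa$ is trivial on $V$. Write $\sigma=\sigma_1\sigma_7$ with $\sigma_1\in S$ and $\sigma_7\in E_7$ of order $3$, and let $\zeta=\kappa(\sigma)$. At its two fixed points $\sigma$ acts by $\sigma_7$ and by $\alpha(\zeta^2)\sigma_7$. The second element is $S$-conjugate to $\sigma$, so it has type $A_8$. For the first we use~\eqref{strings}. An involution of $V$ has trace $-7$ on $\fe_7$. As $\dim\fe_7^{\fA_4}=8$, the trace of $\sigma_7$ on $\fe_7$ is $-2$. As $\sigma$ has trace $-4$ on $\fg$, the trace of $\sigma_7$ on $\BC^{56}$ is $2$. So $\sigma_7$ has trace $-2+4+3=5$ on $\fg$, and its type is $E_6A_2$. Thus $\CF_\kappa\in\CX_\mix$. The two choices of $\kappa$ give the two orderings in Section~\ref{stacks}.

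The space $H^1(\tS,\ad\CF_\kappa)=H^1(\CO(-2))\otimes\kappa^{-2}$ has no invariants, so $\CF_\kappa$ is an open point. The automorphism group of the underlying bundle has Levi factor $\alpha(\Gm)\cdot E_7$. Its unipotent radical has two layers,
\[
H^0(\CO(1))\otimes\BC^{56}\otimes\kappa\quad\text{and}\quad H^0(\CO(2))\otimes\kappa^2 .
\]
The second layer has no invariants. By Lemma~\ref{borovik}(c), the invariants of the Levi factor are $\alpha(\Gm)\times PGL_3$. This gives the description of $J_\mix$. The last assertion holds because $S$ commutes with $PGL_3$.

The subgroup $\Gm\subset J_\mix$ acts on $\det R\Gamma(\tS,\ad\CF_\kappa)$ with weight $\sum_\beta(\beta,\alpha)^2=120$. By~\eqref{picard}, the restriction $\Pic\CX_\mix\to\Pic BJ_\mix$ is therefore injective. A divisor in the complement of $BJ_\mix$ would thus be cut out by a regular function. This is impossible, since functions on $BJ_\mix$ are constant.
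\end{proof}

\subsection{The Hurwitz component}
Let $g\geq11$ be odd. Then $2g+10$ is a multiple of $4$ and is at least $32$, so we can write
\[
2g+10=60k+20c_2+12c_3,\qquad k\geq0,\quad 0\leq c_2\leq2,\quad 0\leq c_3\leq4 .
\]
We have $c_2=c_3=0$ exactly when $g\equiv25\pmod{30}$. Take $Q=\BP^1$, and choose $y_1,y_2,y_3$ of the icosahedral types on which $\alpha$ takes the values $0$, $c_2/3$, $c_3/5$. This fixes models at all three points.

\begin{Prop}\label{hurwitz}
There is a component of $\CM_\ico(\BP^1)$ which is $PGL_2$-equivariantly birational to $\Hur_{g,6}$ and meets the image of $\CM_\ico^\infty$. The function field $\Omega_0$ of the component of $\CM_\ico^\infty$ over it is purely transcendental over $\BC$.
\end{Prop}

\begin{proof}
Let $O\subset\fg$ be the minimal nilpotent orbit; it is rational of dimension $58$. Take distinct $t_1,\dots,t_k\in\Sigma\setminus\{p_1,p_2,p_3\}$, points $x_j\in\BA^1\subset Q$ and elements $n_j\in O$. Modify the trivial bundle on $\Sigma\times Q$ along the lines $t=t_j$ by means of
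\[
\exp\frac{n_j}{(t-t_j)(x-x_j)} .
\]
This formula parametrizes the orbit of an affine root subgroup $SL_2$ in the affine Grassmannian, so the modification extends over $x=x_j$. It is a copy of $\CE_y$ with $y\in\Lambda$ and $\alpha(y)=1$.

We obtain a point $\CF$ of $\CM_\triv(\BP^1)$ with $\nu=k$, together with a trivialization along $\Sigma\times\infty$. This pair determines the data $(t_j,x_j,n_j)$ up to order, and it has no automorphisms. Its deformation space $H^1(\ad\CF(0,-1))$ has dimension $60k$. Hence a component of the moduli space of such pairs is birational to $\Sym^k(\Sigma\times\BA^1\times O)$, which is rational by~\cite{mat}.

Consider the corresponding component of $\CM_\triv^\infty$, with trivial models at the three points. The level structure at $p_1$ modulo $t$ amounts to a trivialization along $\Sigma\times\infty$. The remaining data are the $u_i$ and points of $G[[t]]$ or of its first congruence subgroup. So the function field $\Omega_0$ of this component is purely transcendental. By Proposition~\ref{hecke}, it is also a component of $\CM_\ico^\infty$. It lies over a component $\CM$ of $\CM_\ico(\BP^1)$ with $\nu=k+c_2/3+c_3/5$. By Proposition~\ref{birational} and~\eqref{branch}, $\CM$ is birational to a component of the stack of simply branched sextic covers with $2g+10$ branch points.

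Since $\Hur_{g,6}$ is irreducible, it remains to see that these covers are connected. Let $\mathcal B$ be the stack of $G$-bundles on $\Sigma$ trivialized on the formal discs at the $p_i$. Evaluation at $x=\infty$ factors as $\CM^\infty\to\mathcal B\to\CX_\ico$. On the open part described above, the first map is smooth with irreducible fibers, parametrized by the $(t_j,x_j,n_j)$ and the $u_i$. The second map is a torsor under the connected group $\prod P_{y_i}$. Hence the pullback of the universal cover of $B\fS_6$ is irreducible.

In other words, our covers together with a numbering of the fiber over $\infty$ form an irreducible family. The monodromy subgroup of $\fS_6$ is constant along this family, and renumbering conjugates it. So it is normal. It contains a transposition, and therefore equals $\fS_6$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{proof}

\subsection{The icosahedral side}\label{icosahedral}
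Let $Q$ be the generic conic. Twisting the component of Proposition~\ref{hurwitz} by $\CT$, we get a component $\CM$ of $\CM_\ico(Q)$. Its function field is
\[
F=\BC(\Hur_{g,6}\times\fsl_2\times\fsl_2)^{PGL_2}.
\]
The group $PGL_2$ acts generically freely on $\Hur_{g,6}$. By descent of vector bundles, $F$ is purely transcendental over $\BC(\CH_{g,6})$.

We impose level structures at $p_2$ and $p_3$ only, with the models of degrees $c_2$ and $c_3$. The generic point of $\CM$ lies in the image of $\CM^\infty$. Over $F(Q)$ its torsors $E'_2,E'_3$ are induced from an $\fS_6$-torsor. We have $H^2(\fS_6,\BZ/m)=0$ for odd $m$, so the homomorphisms $\fS_6\to L_{y_i}$ lift to $SL_9$ and to $SL_5\times SL_5$. Hence both torsors are trivial over $F(Q)$.

By Corollary~\ref{rational}, the function field of $\CM^r$ for large $r$ is purely transcendental over $\BC(\CH_{g,6})$. So is the function field $\Omega$ of $\CM^\infty$.

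\subsection{Proof of (a)}
We change the models as follows. If $c_3\ne0$, we keep the model at $p_2$, and at $p_3$ we take the model of type $E_6A_2$ whose degree, $1$ or $2$, has the parity of $c_3$. If $c_3=0$, then $c_2\neq0$. In this case we take the model of type $E_6A_2$ and degree $c_2$ at $p_2$, and the model of type $A_8$ and degree $0$ at $p_3$.

The new models are matched with the old ones. We obtain a component $\CM'$ of $\CM_\mix(Q)$, on which $3\nu$ is an integer by Section~\ref{maps}. In view of Proposition~\ref{hecke}, it suffices to prove that $\CM'^r$ is stably rational over $K$ for large $r$.

By Lemma~\ref{smooth} and Proposition~\ref{mixed}, $\CM'$ is birational to a component of $\Bun_{J_\mix}(Q)$. Consider the tautological $J_\mix$-torsor on $Q_\Omega$. It gives a line bundle of some degree $j$ and a $PGL_3$-torsor. We check that both descend to $K$.

The bundle $\ad\CF$ on $\tS\times Q$ has a filtration by the weights $i$ of $\alpha$. Geometrically, its graded pieces are the products of $\CO(i,ij)$ with bundles of degree zero pulled back from $Q$. Hence $\chi(\ad\CF(-1,-1))=120j$, and $j=-6\nu$ is even. So the line bundle is a power of $\omega_Q$.

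Let $a$ be the Brauer class of the $PGL_3$-torsor over $\Omega(Q)$. By Lemma~\ref{borovik}(d), the $SL_9/\mu_3$-torsor at the point of type $A_8$ has class $\pm2a$. The level structure identifies this torsor with that of the model, which is generically trivial. So $a=0$, and the $PGL_3$-torsor is $\BP(W)$ for a vector bundle $W$ of rank $3$. Geometrically $W$ is balanced, because our point is generic. We may assume that $\deg W$ is even: this is automatic if $Q_\Omega$ is not split, and otherwise we twist by $\CO(1)$. Then the summand of odd degree in $W$ has even multiplicity. Since $\CO(1)^{\oplus2}$ is defined over $K$, there is a bundle $W_0$ on $Q$ with the same splitting type. By Hilbert's Theorem~90, $W\simeq W_0\otimes\Omega$.

Let $\CU$ be the vector bundle on $Q$ associated with the representation $U$ and the $(PGL_3\times\Gm)$-torsor just found. Put $Y=H^1(Q,\CU)$, a vector space over $K$. The map $Y\to\Bun_{J_\mix}(Q)$ is a torsor, over a dense open substack of our component, under the $K$-rational group
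\[
H=\bigl((\Aut W_0)/\Gm\times\Gm\bigr)\ltimes H^0(Q,\CU).
\]
We have shown that the tautological $\Omega$-point lifts to $Y$. Hence, for large $r$, the variety $Y^r=Y\times_{\Bun_{J_\mix}(Q)}\CM'^r$ is birational to $H\times\CM'^r$.

On the other hand, the $J_\mix$-torsor given by the generic point of $Y$ is trivial over $K(Y)(Q)$. So are the induced torsors $E'_2,E'_3$. By Corollary~\ref{rational}, $Y^r$ is birational to the product of $Y$ and an affine space. Thus $\CM'^r$ is stably rational over $K$, and (a) is proved. \qed

\subsection{Zero-cycles}
Let $p$ be a prime. Call an extension $F'/F$ of fields containing $\BC$ \emph{$p$-split} if every $F$-variety with an $F'$-point has a closed point of degree prime to $p$. This property passes to subextensions, and it is transitive, by spreading out. Purely transcendental extensions are $p$-split. So is the function field of a smooth variety which has a closed point of degree prime to $p$, by the moving lemma for zero-cycles.

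\begin{Lem}\label{diagonal}
Let $X$ be a smooth projective variety. Suppose that for every prime $p$ the field $\BC(X)$ has a $p$-split extension which is purely transcendental over $\BC$. Then $X$ is unirational and has an integral decomposition of the diagonal.
\end{Lem}

\begin{proof}
For each $p$ we get a smooth projective rational variety $Y$ and a dominant morphism $Y\to X$ whose generic fiber has a closed point of degree $d$ prime to $p$. On $Y_{\BC(X)}$ this point is rationally equivalent to $d$ times a point of $Y(\BC)$. Let $\eta$ be the generic point of $X$ and $x\in X(\BC)$; the class of $x$ does not depend on its choice, as $X$ is unirational. Pushing forward, we get $d(\eta-x)=0$ in $CH_0(X_{\BC(X)})$. The integers $d$ so obtained have no common factor.
\end{proof}

\subsection{Proof of (b) at the odd primes}
Now $c_2=c_3=0$ and $k>0$. Let $p$ be odd. We claim that $\Omega_0$ is $p$-split over $\BC(\CH_{g,6})$.

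The extension $\BC(\Hur_{g,6})/\BC(\CH_{g,6})$ is the function field of a $PGL_2$-torsor, so it is $p$-split. By~\eqref{fiber}, $\Omega_0$ is purely transcendental over the function field of a torsor under $L_{y_1}\times L_{y_2}\times L_{y_3}$ over $\BC(\Hur_{g,6})$. The last two factors of this torsor become trivial over the function field of $\BP^1$, by the argument of Section~\ref{icosahedral}, and so they are trivial. The first factor splits over an extension of degree prime to $p$, because $2$ is the only torsion prime of a group of type $D_8$~\cite[\S2]{se}.

\subsection{Proof of (b) at the prime $2$}
Replace the model at $p_3$ by the one of type $A_8$ and degree $0$. Then $\Omega$ is the function field of $\CM'^\infty$ for a component $\CM'$ of $\CM_\tet(Q)$ with $\nu=k$. By Proposition~\ref{birational} and~\eqref{branch}, the tautological $\Omega$-point is a double cover $\pi\colon C\to Q_\Omega$ with $12k$ branch points, together with a $PGL_3$-torsor on $C$. The cover comes from an $\Omega$-point of the open set $R\subset H^0(Q,\omega_Q^{-6k})$ of sections with simple zeros.

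The line bundle $N=\pi^*\omega_Q^{-1}$ has degree $4$. Choose $j$ such that $4j$ is the degree of the torsor modulo $3$. The obstruction to writing the torsor as $\BP(W)$ with $\det W=N^j$ lies in $H^2(C,\mu_3)$ and vanishes geometrically. By the Hochschild--Serre spectral sequence, it vanishes over the fixed field of a Sylow $2$-subgroup of the Galois group. So $W$ exists over an extension $\Omega'/\Omega$ of odd degree. For large $i$, two general sections of $W\otimes N^i$ give an exact sequence
\[
0\to(N^{-i})^{\oplus2}\to W\to N^{j+2i}\to0,\qquad\text{and}\quad H^1(W\otimes N^i)=0 .
\]

Let $Y$ be the vector bundle over $R$ with fibers $\Ext^1(N^{j+2i},(N^{-i})^{\oplus2})$. It is rational over $K$. The map $Y\to\CN_\tet(Q)$ is smooth at the $\Omega'$-point just constructed. Indeed, the exact sequence
\[
0\to\mathcal Hom(N^{j+2i},(N^{-i})^{\oplus2})\to\mathcal End_0W\to(W\otimes N^i)^{\oplus2}\to0
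\]
shows that $\Ext^1$ surjects onto $H^1(\mathcal End_0W)$. Replace $Y$ by the locus where this map is smooth. The function field $\Omega_2$ of $Y\times_{\CN_\tet(Q)}\CM'^\infty$ is then $2$-split over $\Omega$, and hence over $\BC(\CH_{g,6})$.

Over $K(Y)(Q)$, the $J_\tet$-torsor given by the generic point of $Y$ is induced from $\langle\gamma\rangle$, since vector bundles are generically trivial. A subgroup of order $2$ in $SL_9/\mu_3$ lifts to $SL_9$, so $E'_2$ and $E'_3$ are trivial over $K(Y)(Q)$. By Corollary~\ref{rational}, $\Omega_2$ is purely transcendental over $K(Y)$, and hence over $\BC$. Lemma~\ref{diagonal} now gives (b). \qed

\section{Discussion}\label{discussion}

\subsection{The remaining residue class}
We have not proved stable rationality for $g\equiv25\pmod{30}$. In this case the models at $p_2$ and $p_3$ both have degree $0$, whereas the proof of Proposition~\ref{forms} for the type $E_6A_2$ needs a positive degree. We are therefore led to $\CX_\tet$ instead of $\CX_\mix$. The price is the extension of odd degree needed to lift a $PGL_3$-torsor on a hyperelliptic curve to a vector bundle with fixed determinant.

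\subsection{Rationality}
The level structures add transcendental parameters on both sides of the Hecke correspondence. We do not know how to cancel them, so the rationality of the hexagonal locus in odd genus remains open.

\end{document}
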